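\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Th}{\Theta^3_{\Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\td}{\widetilde{d}}
\newcommand{\tC}{\widetilde{C}}
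\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SL}{\mathrm{SL}_2}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\im}{im}

\title{The volume filtration in instanton Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We refine the Chern--Simons filtration on equivariant instanton Floer homology by the volumes of the Galois conjugates of flat connections. From the refinement we extract integer-valued homomorphisms on the homology cobordism group. As an application, we show that for every $v\ge 0$ the quotient of this group by all homology spheres of volume at most $v$ has a $\Z^\infty$ summand. In particular, so do the quotients by Seifert fibered spaces and by graph manifolds.
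\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Instanton Floer homology is the Morse homology of the Chern--Simons functional on the space of $\SU$ connections over a homology 3-sphere. Two of its structures interact well with homology cobordisms. The first is an equivariant structure, from which Fr{\o}yshov \cite{Fro} obtained a surjection $h\colon \Th\to \Z$ from the homology cobordism group. The second is the filtration by the values of the functional, which underlies the real-valued invariants of Daemi \cite{Dae} and of Nozaki, Sato and Taniguchi \cite{NST}. Daemi and Scaduto \cite{DS1} developed both structures for singular instantons, and proved a connected sum theorem for them.

Mares, Nozaki and Taniguchi \cite{MNT} recently connected this theory to hyperbolic geometry. A flat $\SU$ connection has volume zero, but its Galois conjugates need not, and their volumes agree at the two ends of a cobordism over which the connection extends.

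In this paper we build these volumes into the filtration itself, and we turn the result into homomorphisms from $\Th$ to $\Z$. For a 3-manifold $Y$, write $\Vol(Y)$ for the sum of the volumes of the hyperbolic pieces of its geometric decomposition. This is a universal constant times the simplicial volume \cite{Som,Thu}. Let $\Theta_v\subseteq \Th$ be the subgroup generated by the homology spheres with $\Vol(Y)\le v$. Our main application is the following:

\begin{thm}\label{thm:main}
For every $v\ge 0$, the group $\Th/\Theta_v$ has a direct summand isomorphic to $\Z^\infty$.
\end{thm}

\subsection{Homomorphisms from the volume filtration}

Let $\cF$ be the space of bounded real functions on $\Gal(\Qb/\Q)$, with the supremum norm. A representation $\rho\colon\pi_1(Y)\to \SL(\C)$ has a \emph{label} $\beta(\rho)\in \cF$, which records the volumes of its Galois conjugates; see Section~\ref{sec:labels}. We write $\Omega(Y)\subseteq\cF$ for the finite set of labels of irreducible $\SU$ representations. A subset of $\cF$ is \emph{sum-free} if it contains no $b_1,b_2,b_3$, distinct or not, with $b_1=b_2+b_3$. We call a cobordism $W$ \emph{negative definite} if $H_1(W;\Z)=0$ and $b^+(W)=0$.

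We give the group $\Gamma=\Z\times\R\times \cF$ a lexicographic order, and write $\bar\gamma$ for the $\cF$-component of $\gamma\in\Gamma$.

\begin{thm}\label{thm:homs}
For each $c\in\C$ and each positive $\gamma\in\Gamma$ there is a homomorphism
\[
\varphi_{c,\gamma}\colon \Th\to\Z,
\]
and these homomorphisms have the following properties.
\begin{enumerate}
\item\label{homs-1} If $\varphi_{c,\gamma}(Y)\neq 0$, then $\bar\gamma$ is a difference of two elements of $\Omega(Y)\cup\{0\}$. In particular, $\|\bar\gamma\|\le 2\Vol(Y)$.
\item\label{homs-2} Suppose that there is a negative definite cobordism from $S^3$ to $Y$, that $h(Y)\neq 0$, and that $\Omega(Y)$ is sum-free. Then $\varphi_{c,\gamma}(Y)=1$ for some $c$ and $\gamma$ with $\bar\gamma\in\Omega(Y)$.
\end{enumerate}
\end{thm}

Roughly, $\varphi_{c,\gamma}(Y)$ is a signed count of the differentials of length $\gamma$ in the smallest complex locally equivalent to the instanton complex of $Y$. The model for this is the family $\phi_n$ which Dai, Hom, Stoffregen and Truong \cite{DHST1} constructed in involutive Heegaard Floer homology. The use of two valuations follows their later work \cite{DHST2}, and the passage to a smallest complex follows Hendricks, Hom and Lidman \cite{HHL}. We prove additivity by a determinant argument, which does not require a classification of the local equivalence classes.

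\subsection{Surgeries on two-bridge knots}

To apply Theorem~\ref{thm:homs}, we need homology spheres whose labels are large and form a sum-free set. For a hyperbolic knot $K$, write $\Vol(K)$ for the volume of its complement.

\begin{thm}\label{thm:fillings}
Let $K$ be a hyperbolic two-bridge knot whose determinant is prime, and let $\delta>0$. There is an integer $n_0>0$ such that the following hold for every positive multiple $n$ of $n_0$.
\begin{enumerate}
\item\label{fill-1} Every $b\in\Omega(S^3_{-1/n}(K))$ satisfies $\|b\|>\Vol(K)-\delta$.
\item\label{fill-2} The set $\Omega(S^3_{-1/n}(K))$ is sum-free.
\end{enumerate}
\end{thm}

The proof uses the equidistribution of algebraic points of small height \cite{Bil,Yua}. Heights of Dehn filling points have been studied by Hodgson and by Jeon; see \cite{Jeo}.

\subsection{An application to the homology cobordism group}

Furuta \cite{Fur} and Fintushel and Stern \cite{FS} found a $\Z^\infty$ subgroup of $\Th$, and Dai, Hom, Stoffregen and Truong \cite{DHST1} found a $\Z^\infty$ summand. Both are spanned by Seifert fibered spaces. On the other hand, Myers \cite{Mye} showed that every class has a hyperbolic representative. This raises the question of how much geometric complexity a generating set must have.

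Write $\Theta_{SF}$ and $\Theta_G$ for the subgroups generated by Seifert fibered spaces and by graph manifolds, so that $\Theta_{SF}\subseteq\Theta_G=\Theta_0$. Hendricks, Hom, Stoffregen and Zemke \cite{HHSZ1} proved that $\Theta_{SF}\neq \Th$. They later showed that $\Th/\Theta_{SF}$ contains a $\Z^\infty$ subgroup \cite{HHSZ2}. Their examples are graph manifolds. Mares, Nozaki and Taniguchi \cite{MNT} proved that $\Theta_G\neq\Th$, by showing that $1/2$ surgery on the mirror of $5_2$ minimizes volume in its homology cobordism class.

A lower bound on the volume of a class does not prevent the class from being a sum of classes of small volume. The homomorphisms of Theorem~\ref{thm:homs} do prevent this. Let $K(a_1,\dots,a_{2g})$ denote the two-bridge knot which bounds the linear plumbing of $2g$ unknotted annuli, the $i$th of which has $a_i$ right-handed full twists.

\begin{thm}\label{thm:summand}
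Suppose that $K=K(a_1,\dots,a_{2g})$ is hyperbolic, that its determinant is prime, and that all $a_i\geq 1$. Let $0\le v<\Vol(K)/2$. Then there are integers $0<n_1<n_2<\cdots$ and a homomorphism $\Th\to\Z^\infty$ which vanishes on $\Theta_v$ and takes the manifolds $S^3_{-1/n_i}(K)$ to a basis.
\end{thm}

There are such knots of arbitrarily large volume, so Theorem~\ref{thm:main} follows. The knot $K(2,1)$ is $5_2$, which has determinant $7$. Taking $v=0$ gives:

\begin{cor}
The groups $\Th/\Theta_{SF}$ and $\Th/\Theta_G$ each have a $\Z^\infty$ summand spanned by surgeries on the knot $5_2$.
\end{cor}

\begin{rem}
Our proof does not give explicit values for the $n_i$. Since all of our examples are surgeries on knots, we also leave open the question from \cite{HHSZ2} of whether surgeries on knots in $S^3$ generate $\Th$.
\end{rem}

\subsection{Organization}

Section~\ref{sec:labels} defines the labels. Section~\ref{sec:double} constructs homomorphisms on a local equivalence group of pairs of spectral sequences, and Section~\ref{sec:complexes} obtains such pairs from labeled $\cS$-complexes. In Section~\ref{sec:instanton} we label the complexes of Daemi and Scaduto and prove Theorem~\ref{thm:homs}. Section~\ref{sec:fillings} contains the proof of Theorem~\ref{thm:fillings}, and does not use Sections~\ref{sec:double}--\ref{sec:instanton}. Theorems~\ref{thm:summand} and~\ref{thm:main} are proved in Section~\ref{sec:application}.

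\section{Volumes and labels}\label{sec:labels}

In this section we recall volumes of representations and define the labels. The idea of transporting the volumes of Galois conjugates across a cobordism is due to \cite{MNT}.

\subsection{Volumes of representations}

Let $Y$ be a closed, connected, oriented 3-manifold and let $\rho\colon\pi_1(Y)\to\SL(\C)$. Pulling back the volume form by a smooth $\rho$-equivariant map $\widetilde Y\to\mathbb H^3$ gives a 3-form on $Y$. Its integral is the \emph{volume} $\vol(\rho)$. We use three standard facts.
\begin{enumerate}[label=($V$-\arabic*)]
\item\label{V1} The function $\vol$ is constant on each connected component of $\Hom(\pi_1(Y),\SL(\C))$ \cite{Rez,BCG}.
\item\label{V2} We have $|\vol(\rho)|\le\Vol(Y)$ \cite[Section~5.1]{Rez}.
\item\label{V3} If $W$ is a compact, connected, oriented 4-manifold and $\rho\colon\pi_1(W)\to\SL(\C)$, then the volumes of the restrictions of $\rho$ to the oriented components of $\partial W$ sum to zero. This is Stokes' theorem.
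\end{enumerate}

\subsection{Labels}

Regard $\Qb$ as a subfield of $\C$. For a finitely presented group $\pi$, the algebraic set $\Hom(\pi,\SL(\C))$ is defined over $\Q$. It has finitely many connected components. Each of them contains algebraic points, and $\Gal(\Qb/\Q)$ permutes them.

\begin{define}
Given $\rho\colon\pi_1(Y)\to\SL(\C)$, choose $\rho'\colon\pi_1(Y)\to\SL(\Qb)$ in the same component. The \emph{label} of $\rho$ is the function
\[
\beta(\rho)\colon\Gal(\Qb/\Q)\to\R,\qquad \sigma\mapsto\vol(\sigma\circ\rho').
\]
\end{define}

By \ref{V1}, the label depends only on the component of $\rho$. In particular it is invariant under conjugation, and $\Omega(Y)$ is finite. The trivial representation has label $0$. By \ref{V2},
\begin{equation}\label{eq:norm}
\|\beta(\rho)\|\le\Vol(Y).
\end{equation}

\begin{lem}\label{lem:label-cobordism}
For $W$ and $\rho$ as in \ref{V3}, the labels of the restrictions of $\rho$ to the oriented components of $\partial W$ sum to zero.
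\end{lem}

\begin{proof}
Move $\rho$ within its component to an algebraic representation $\rho'$ of $\pi_1(W)$. This does not change the labels on the boundary. Now apply \ref{V3} to $\sigma\circ\rho'$ for each $\sigma$.
\end{proof}

We fix a total order on $\cF$ which is compatible with addition, for instance the lexicographic order with respect to an ordered basis. The choice will not matter. We then order
\[
\Lambda=\R\times\cF\qquad\text{and}\qquad\Gamma=\Z\times\Lambda
\]
lexicographically. We view $\R=\R\times\{0\}$ as a subgroup of $\Lambda$, and $\Lambda=\{0\}\times\Lambda$ as a subgroup of $\Gamma$.

\section{Double sequences and local equivalence}\label{sec:double}

In this section we construct a local equivalence group and a family of homomorphisms from it to $\Z$. Vector spaces are complex, finite dimensional and $\Z/2$-graded. Tensor products and duals carry the Koszul signs.

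\subsection{Double sequences}

Let $I$ be a totally ordered set. A \emph{spectral sequence} on $X$, indexed by $I$, consists of indices $\gamma_1<\dots<\gamma_m$ and odd differentials $d_{\gamma_j}$ on pages $E_{\gamma_j}$. Here $E_{\gamma_1}=X$, and each later page is the homology of the previous one. The homology of the last page is $E_\infty$. We identify spectral sequences which differ by inserting zero differentials, so $E_\gamma$ and $d_\gamma$ make sense for every $\gamma\in I$.

Each page is a subquotient of $X$ with the same Euler characteristic as $X$. A \emph{morphism} is an even linear map which commutes with the first differential, whose induced map commutes with the second, and so on. Direct sums, tensor products and duals are formed page by page, using the K\"unneth theorem.

\begin{define}
A \emph{double sequence} is a vector space $X$ with a spectral sequence ${}^1E$ indexed by $\Z_{>0}$ and a spectral sequence ${}^2E$ indexed by $\Gamma_{>0}$, such that ${}^1E_\infty$ and ${}^2E_\infty$ are both one-dimensional and even. A \emph{morphism} is a linear map which is a morphism for both spectral sequences. It is \emph{local} if it induces an isomorphism on ${}^1E_\infty$.
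\end{define}

We write ${}^iE_\infty=Z^i/B^i$, where $B^i\subseteq Z^i\subseteq X$. The trivial double sequence is $\C$, with no differentials. A morphism $\C\to X$ is an even vector in $Z^1\cap Z^2$. A morphism $X\to\C$ is an even functional which vanishes on $B^1+B^2$.

\subsection{Local equivalence}

Write $X\le X'$ if there is a local morphism $X\to X'$. We say that $X$ and $X'$ are \emph{locally equivalent} if $X\le X'$ and $X'\le X$.

\begin{lem}\label{lem:order}
The local equivalence classes form a totally ordered abelian group $\mathfrak D$ under tensor product.
\end{lem}

\begin{proof}
A tensor product of local morphisms is local. Evaluation and coevaluation are morphisms between $X\otimes X^*$ and $\C$, and they are local because ${}^1E_\infty(X)$ is one-dimensional. So $\mathfrak D$ is a partially ordered abelian group.

It remains to compare an arbitrary $X$ with $\C$. If $Z^1\not\subseteq B^1+B^2$, then some even functional vanishes on $B^1+B^2$ but not on $Z^1$, and so $X\le\C$. Otherwise, take an even vector in $Z^1\setminus B^1$ and write it as $b_1+b_2$, with $b_i\in B^i$ even. Then $b_2$ lies in $Z^1\cap Z^2$ but not in $B^1$, and so $\C\le X$.
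\end{proof}

We call a double sequence \emph{minimal} if it has the smallest dimension in its local equivalence class.

\begin{lem}\label{lem:minimal}
Let $A$ be minimal.
\begin{enumerate}
\item\label{min-1} If $A'$ is minimal and locally equivalent to $A$, then every local morphism $A\to A'$ is an isomorphism.
\item\label{min-2} If $X$ is locally equivalent to $A$, then $X\cong A\oplus N$, where both spectral sequences of $N$ converge to zero.
\end{enumerate}
\end{lem}

\begin{proof}
First note that a summand $N$ of a double sequence with ${}^1E_\infty(N)=0$ also has ${}^2E_\infty(N)=0$. Indeed, the latter has Euler characteristic zero and dimension at most one.

Let $f\colon A\to A$ be local. Let $e$ be the projection onto the sum of the generalized eigenspaces of $f$ with non-zero eigenvalue. It is a polynomial in $f$, hence a morphism, and it induces the identity on ${}^1E_\infty$. So $eA$ is a double sequence locally equivalent to $A$. Minimality gives $e=1$. Thus $f$ is invertible, and its inverse is a morphism because it is a polynomial in $f$.

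Part~\eqref{min-1} follows by composing with a local morphism $A'\to A$. For part~\eqref{min-2}, a composite of local morphisms $A\to X\to A$ is an automorphism, so $A$ is a summand of $X$ which carries ${}^1E_\infty(X)$.
\end{proof}

\subsection{Homomorphisms}

For $\gamma\in\Gamma_{>0}$, set
\[
\kappa_\gamma(X)=\rk\big({}^2d_\gamma|_{\mathrm{odd}}\big)-\rk\big({}^2d_\gamma|_{\mathrm{even}}\big).
\]
Define $\phi_\gamma\colon\mathfrak D\to\Z$ by $\phi_\gamma(X)=\kappa_\gamma(A)$, where $A$ is minimal and locally equivalent to $X$. This is well defined by Lemma~\ref{lem:minimal}.

\begin{prop}\label{prop:additive}
The map $\phi_\gamma$ is a homomorphism.
\end{prop}

\begin{proof}
Let $\zeta$ be a root of unity. Let $X^\zeta$ be obtained from $X$ by multiplying ${}^2d_\gamma$ by $\zeta$. This changes neither the pages nor the morphisms, and it commutes with tensor products. It therefore defines an order-preserving bijection of $\mathfrak D$ of finite order. Such a bijection of a totally ordered set is the identity. By Lemma~\ref{lem:minimal}, every minimal $A$ admits an isomorphism $g\colon A\to A^\zeta$.

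Any such $g$ acts on all of the pages. Let $g_i$ be the scalar by which it acts on ${}^iE_\infty$. We claim that
\begin{equation}\label{eq:sdet}
g_1=\zeta^{\kappa_\gamma(A)}g_2.
\end{equation}
Write $\sdet$ for the determinant on the even part divided by the determinant on the odd part. On a page $(E,d)$ we have
\[
\sdet(g|E)=\sdet(g|H(E))\cdot\sdet(g|\im d)\cdot\sdet(g|E/\ker d).
\]
The map $d$ is an odd isomorphism from $E/\ker d$ to $\im d$. If $gd=dg$, the last two factors therefore cancel. The only exception is $d={}^2d_\gamma$, where $gd=\zeta dg$ and their product is $\zeta^{\kappa_\gamma(A)}$. Computing $\sdet(g|A)$ along each of the two spectral sequences gives \eqref{eq:sdet}.

Now let $A$ and $A'$ be minimal, with isomorphisms $g$ and $g'$ as above. By Lemma~\ref{lem:minimal}, $A\otimes A'=A''\oplus N$, where $A''$ is minimal and both spectral sequences of $N$ converge to zero. Let $g''\colon A''\to(A'')^\zeta$ be the corresponding component of $g\otimes g'$. It acts on ${}^iE_\infty$ by $g_ig_i'$. It is thus local, and hence an isomorphism. Applying \eqref{eq:sdet} three times gives
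\[
\zeta^{\kappa_\gamma(A'')}=\zeta^{\kappa_\gamma(A)+\kappa_\gamma(A')}.
\]
This holds for all roots of unity $\zeta$, so the exponents are equal.
\end{proof}

\section{Labeled $\cS$-complexes}\label{sec:complexes}

In this section we describe the algebraic structure which instanton theory will provide, and we associate double sequences to it. We then prove the algebraic versions of the two parts of Theorem~\ref{thm:homs}.

\subsection{Definitions}

We write $\langle fa,b\rangle$ for the matrix coefficients of a linear map $f$.

\begin{define}\label{def:labeled}
A \emph{labeled $\cS$-complex} is a $\Z/2$-graded vector space $C$ with two anticommuting odd differentials $\td$ and $\chi$, a basis of even and odd elements, and a function $\ell$ from the basis to $\Lambda$. There is a distinguished even basis element $\theta$ with $\ell(\theta)=0$, and we require the following.
\begin{enumerate}[label=($S$-\arabic*)]
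\item\label{S1} The homology of $\chi$ is spanned by $\theta$. If $\langle\chi a,b\rangle\ne0$, then $a,b\neq\theta$ and $\ell(a)-\ell(b)=\frac14$.
\item\label{S2} If $\langle\td a,b\rangle\ne0$, then $\ell(a)-\ell(b)+\frac14\ge0$. The inequality is strict if $a$ or $b$ is $\theta$.
\end{enumerate}
A \emph{local map} is an even map $f\colon C\to C'$ which commutes with $\td$ and $\chi$, has $\langle f\theta,\theta'\rangle\neq0$, and satisfies $\ell(a)\ge\ell(b)$ whenever $\langle fa,b\rangle\ne0$.
\end{define}

The \emph{weight} $\beta(a)$ of a basis element is the $\cF$-component of $\ell(a)$. The tensor product of two labeled $\cS$-complexes is again one: both $\td$ and $\chi$ extend by the Leibniz rule, $\ell(a\otimes a')=\ell(a)+\ell(a')$, and the distinguished element is $\theta\otimes\theta'$. The \emph{trivial} complex is spanned by $\theta$.

\subsection{Bockstein spectral sequences}\label{sec:bockstein}

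Let $\K$ be the field of series $\sum_{\gamma\in\Gamma}u_\gamma t^\gamma$ with complex coefficients and well-ordered support. The valuation of a series is its least exponent. Let $\cO$ be the valuation ring and $\fm$ its maximal ideal, so that $\cO/\fm=\C$.

Let $(\cP,\partial)$ be a finitely generated, free, $\Z/2$-graded complex over $\cO$. Then $\cP$ has a \emph{bar basis}, consisting of elements $p_j,q_j,s_k$ with
\[
\partial p_j=t^{\gamma_j}q_j\quad(\gamma_j\ge0),\qquad\partial q_j=\partial s_k=0.
\]
To construct one, start from any basis and choose a coefficient $\langle\partial a,b\rangle=t^\gamma u$ of least valuation, with $u$ a unit. Put
\begin{equation}\label{eq:elimination}
p=a,\qquad q=t^{-\gamma}\partial a,\qquad \alpha(y)=t^{-\gamma}u^{-1}\langle\partial y,b\rangle.
\end{equation}
Then $\alpha$ takes values in $\cO$. The elements $a'-\alpha(a')p$, for basis elements $a'\neq a,b$, form a basis of the subcomplex on which $\alpha$ and the $b$-coordinate vanish. This subcomplex is complementary to the span of $p$ and $q$, and we continue by induction. We call $(p_j,q_j)$ a \emph{bar of length} $\gamma_j$.

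The \emph{Bockstein spectral sequence} is a spectral sequence on $X=H(\cP/\fm\cP)$, indexed by $\Gamma_{>0}$. Its page $E_\gamma$ is $Z_\gamma/B_\gamma$. Here $Z_\gamma$ consists of the classes of those $y\in\cP$ with $\partial y\in t^\gamma\cP$. The subspace $B_\gamma$ is spanned by the classes of those $t^{-\gamma'}\partial y$ which lie in $\cP$, for $0<\gamma'<\gamma$. The differential is $d_\gamma[y]=[t^{-\gamma}\partial y]$.

In a bar basis, $X$ has as a basis the $s_k$ and the ends of the bars of positive length. The subspace $B_\gamma$ is spanned by the $q_j$ with $0<\gamma_j<\gamma$. The differential $d_\gamma$ sends $p_j$ to $q_j$ when $\gamma_j=\gamma$, and vanishes on the other basis elements. Thus $E_\infty$ is spanned by the $s_k$, and has the same dimension as $H(\cP\otimes\K)$.

Chain maps induce morphisms of Bockstein spectral sequences. The differentials satisfy the Leibniz rule, so the K\"unneth isomorphism identifies the spectral sequence of $\cP\otimes\cP'$ with the tensor product of the spectral sequences. All of this applies equally over $\C[[x]]$, with $\Z$ in place of $\Gamma$.

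\subsection{The double sequence of a labeled complex}

Let $C$ be a labeled $\cS$-complex. Define $\Delta$ on $C\otimes\K$ by $\Delta a=t^{\ell(a)}a$ for basis elements $a$, and put
\[
\td_t=t^{1/4}\Delta^{-1}\td\,\Delta,\qquad\text{so that}\qquad\langle\td_ta,b\rangle=t^{\ell(a)-\ell(b)+1/4}\langle\td a,b\rangle.
\]
By \ref{S2}, these coefficients lie in $\cO$. Let $\td_0$ be the reduction of $\td_t$ modulo $\fm$. By \ref{S1}, $\Delta^{-1}\chi\Delta=t^{1/4}\chi$. So $\td_t$ and $\td_0$ are differentials which anticommute with $\chi$.

Let $\varepsilon=t^{(1,0)}$, where $(1,0)\in\Z\times\Lambda$. Note that $\varepsilon t^{-\lambda}\in\fm$ for every $\lambda\in\Lambda$. For $c\in\C$, consider the complexes
\[
\cP^1=\big(C[[x]],\ \td_0+x\chi\big),\qquad
\cP^2_c=\big(C\otimes\cO,\ \partial=\td_t+(c+\varepsilon)t^{1/2}\chi\big).
\]
Over $\K$ we have
\begin{equation}\label{eq:conjugate}
\partial=t^{1/4}\Delta^{-1}\big(\td+(c+\varepsilon)\chi\big)\Delta.
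\end{equation}
Both complexes reduce to $(C,\td_0)$ modulo the maximal ideal. Let $X_c(C)$ be the space $H(C,\td_0)$ together with the Bockstein spectral sequences of $\cP^1$ and $\cP^2_c$.

\begin{lem}\label{lem:functor}
The space $X_c(C)$ is a double sequence, and ${}^1E_\infty$ is spanned by $\theta$. Local maps induce local morphisms, and $X_c(C\otimes C')\cong X_c(C)\otimes X_c(C')$.
\end{lem}

\begin{proof}
If $y$ is transcendental over $\C$ and $d$ is a complex matrix, then $\rk(d+y\chi)\ge\rk\chi$, as one sees from the leading coefficient of a minor. Since $\chi$ has one-dimensional homology, it follows from \eqref{eq:conjugate} that $\cP^2_c$ has homology of rank at most one. The same holds for $\cP^1$. The Euler characteristic of $C$ is $1$, so both $E_\infty$ pages are one-dimensional and even.

By \ref{S1} and \ref{S2}, $\cP^1$ is the direct sum of the span of $\theta$ and the span of the other basis elements. Hence $\theta$ spans ${}^1E_\infty$.

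If $f$ is a local map, then $f_t=(\Delta')^{-1}f\Delta$ has coefficients in $\cO$ and commutes with $\td_t$ and $\chi$. So $f_t$ is a chain map on $\cP^2_c$, and its reduction is a chain map on $\cP^1$. The induced map on ${}^1E_\infty$ is multiplication by $\langle f\theta,\theta'\rangle$. Finally, both $\cP^1$ and $\cP^2_c$ commute with tensor products.
\end{proof}

\subsection{Vanishing and non-vanishing}

We say that a series in $\K$ has \emph{weight} $w\in\cF$ if each of its exponents $\gamma$ has $\bar\gamma=w$. An element $\sum u_aa$ of $C\otimes\K$ has weight $w$ if each $u_a$ has weight $w-\beta(a)$. The differential of $\cP^2_c$ preserves weights.

In the step \eqref{eq:elimination}, the unit $u$ and its inverse have weight zero, so the new basis again consists of elements which have weights. Hence $\cP^2_c$ has a bar basis $\{p_j,q_j,s\}$ of such elements, and
\begin{equation}\label{eq:bar-weight}
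\beta(p_j)=\bar\gamma_j+\beta(q_j).
\end{equation}
Modulo $\fm$ this is a homogeneous basis of $C$, graded by weight. So it has the same weights as the original basis, with the same multiplicities.

\begin{prop}\label{prop:vanishing}
If $\phi_\gamma(X_c(C))\ne0$, then $\bar\gamma=\beta(a)-\beta(b)$ for some basis elements $a$ and $b$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:minimal}, a minimal representative is a summand of $X_c(C)$. So ${}^2d_\gamma$ is non-zero on $X_c(C)$, and there is a bar of length $\gamma$. Now apply \eqref{eq:bar-weight}.
\end{proof}

For the next statement, let $\widehat H(C)$ be the homology of $(C[x],\td+x\chi)$ modulo its $\C[x]$-torsion. It is free of rank one, by the first paragraph of the proof of Lemma~\ref{lem:functor}.

\begin{prop}\label{prop:nonvanishing}
Suppose that the set $\Omega=\{\beta(a):a\ne\theta\}$ is sum-free. Suppose also that there is a local map $f$ from the trivial complex to $C$ such that $z=f(\theta)$ does not generate $\widehat H(C)$. Then $\phi_\gamma(X_c(C))=1$ for some $c$ and $\gamma$ with $\bar\gamma\in\Omega$.
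\end{prop}

\begin{proof}
We first choose $c$. Since $z$ is not a generator, there are $c\in\C$ and a cycle $z'(x)\in C[x]$ such that $z=(x-c)z'(x)$ in $\widehat H(C)$. Substitute $x=c+\varepsilon$ and apply $\Delta^{-1}$. By \eqref{eq:conjugate}, the cycle $z_t=\Delta^{-1}z\in\cP^2_c$ is homologous over $\K$ to $\varepsilon\Delta^{-1}z'(c+\varepsilon)$. The latter lies in $\fm\cP^2_c$. In a bar basis, homologous cycles have the same $s$-coordinate. So the $s$-coordinate of $z_t$ lies in $\fm$.

Next we find the bar. A sum-free set does not contain $0$, so $\theta$ is the only basis element of weight zero. Hence exactly one element $y$ of the bar basis has weight zero. Both $y$ and $z_t$ have weight zero and reduce modulo $\fm$ to non-zero multiples of $\theta$. So the $y$-coordinate of $z_t$ is a unit, and in particular $y\neq s$. Also $y$ is not one of the $p_j$, because $z_t$ is a cycle. Thus $y=q_j$ for some $j$. Put $\gamma=\gamma_j$. By \eqref{eq:bar-weight}, $\bar\gamma=\beta(p_j)\in\Omega$, and in particular $\gamma>0$.

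Both ends of any other bar have weights in $\Omega$. By \eqref{eq:bar-weight} and the sum-free hypothesis, no other bar has length $\gamma$. Therefore ${}^2d_\gamma$ has rank one on $X=X_c(C)$, and its image is spanned by the even class $[\theta]$.

It remains to show that this differential occurs in the minimal summand. Write $X=A\oplus N$ as in Lemma~\ref{lem:minimal}, and let $e$ be the projection onto $A$. The space $X$ is graded by weight, and its weight zero part is spanned by $\theta$. Let $\theta^*$ be the functional on $X$ with $\theta^*(\theta)=1$ which vanishes in the other weights.

Since $\theta$ splits off from $\cP^1$, the functional $\theta^*$ vanishes on $B^1$. Since $e$ is the identity on ${}^1E_\infty$, we get $\theta^*(e\theta)=1$. On the other hand, the subspace $B_\gamma$ of the second spectral sequence is spanned by elements $q_k$ with $k\neq j$, which have non-zero weight. So $\theta^*$ descends to ${}^2E_\gamma$, and $e[\theta]\ne0$ on that page. As $e$ commutes with ${}^2d_\gamma$, this differential is non-zero on $A$. Hence $\kappa_\gamma(A)=1$.
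\end{proof}

\section{The volume filtration on the instanton complex}\label{sec:instanton}

In this section we label the instanton complex of a homology sphere and prove Theorem~\ref{thm:homs}. We use the singular instanton complex of an unknot, because the equivariant connected sum theorem is proved in that setting in \cite{DS1}.

\subsection{The complexes of Daemi and Scaduto}

Let $Y$ be a homology sphere and let $O\subseteq Y$ be a based unknot in a ball. A flat singular connection on $(Y,O)$ is a conjugacy class of homomorphisms
\[
\pi_1(Y\setminus O)=\pi_1(Y)*\Z\to\SU
\]
which are traceless on the meridian. We define its label to be that of its restriction to $\pi_1(Y)$. The flat singular connections form a compact space with finitely many components, and the label is constant on each component. There is a unique reducible $\theta$. It is non-degenerate and has label $0$. All of the others restrict to irreducible representations of $\pi_1(Y)$, so their labels lie in $\Omega(Y)$.

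We use three kinds of cobordisms of pairs $(W,S)$:
\begin{enumerate}[label=(\alph*)]
\item\label{cob-a} the product cobordism on $(Y,O)$;
\item\label{cob-b} a negative definite cobordism $W$ from $Y$ to $Y'$, with the annulus $S$ swept out by moving $O$ along an arc;
\item\label{cob-c} the standard cobordisms, in both directions, between $(Y,O)\sqcup(Y',O)$ and $(Y\#Y',O)$.
\end{enumerate}
In \ref{cob-b}, the surface $S$ is null-homologous, and the intersection form of the branched double cover is two copies of that of $W$. So $(W,S)$ is a negative definite pair in the sense of \cite{DS1}.

In each case $S$ lies in a neighborhood of a tree, whose removal does not change $\pi_1(W)$. A flat singular connection on $(W,S)$ therefore gives a representation of $\pi_1(W)$, compatibly with restriction to the ends. By Lemma~\ref{lem:label-cobordism}, its incoming and outgoing labels have the same sum.

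Daemi and Scaduto work over $\mathscr R=\Z[U^{\pm1},T^{\pm1}]$. We extend scalars along a fixed embedding $\mathscr R\hookrightarrow\C$. The first three of the following facts are from \cite[Sections~3, 6 and~7]{DS1}; see in particular \cite[Theorem~7.18]{DS1}.
\begin{enumerate}[label=($I$-\arabic*)]
\item\label{I1} A metric and a small generic perturbation of the Chern--Simons functional determine a complex $\tC(Y)$ with anticommuting differentials $\td$ and $\chi$. It has a basis consisting of $\theta$ and of two elements $a$ and $\chi a$ for each irreducible critical point, and $\chi\theta=0$. A lift of a basis element, that is, a homotopy class of paths from the critical point to $\theta$, has a grading $\gr\in\Z$ and a Chern--Simons value $\CS\in\R$. Changing the lift changes $(\gr,\CS)$ by a multiple of $(4,1)$. The map $\chi$ changes $(\gr,\CS)$ by $(1,0)$, and $\theta$ has $(\gr,\CS)=(0,0)$.
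\item\label{I2} A cobordism of type \ref{cob-b} induces a map $\tC(Y)\to\tC(Y')$. The cobordisms of type \ref{cob-c} induce maps in both directions between $\tC(Y)\otimes\tC(Y')$ and $\tC(Y\#Y')$. These maps commute with $\td$ and $\chi$, and their coefficient from $\theta$ to $\theta$ is $1$. The perturbations used to define them can be taken to tend to zero with those on the ends.
\item\label{I3} Each matrix coefficient of $\td$, or of a map in \ref{I2}, is a weighted count of perturbed singular instantons on the corresponding cobordism, possibly subject to holonomy constraints. If an instanton contributes to the coefficient from $a$ to $b$, then its limits are the critical points underlying $a$ and $b$. There are lifts for which $\CS(a)-\CS(b)$ is twice its topological energy, and for which $\gr(a)-\gr(b)$ is $1$ in the case of $\td$ and $0$ in the other cases. On a tensor product, $\gr$ and $\CS$ are summed over the factors.
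\item\label{I4} The Fr{\o}yshov invariant $h_{\mathscr R}(Y,O)$ of this complex equals $4h(Y)$ \cite[Theorem~7]{DS2}.
\end{enumerate}

We recall the definition of $h_{\mathscr R}$ from \cite[Section~4]{DS1}. Extending scalars from $\C[x]$ to $\C(\!(x^{-1})\!)$ embeds $\widehat H(\tC(Y))$ in $\C(\!(x^{-1})\!)$, and $-h_{\mathscr R}(Y,O)$ is the least degree of a non-zero element of the image. The maps in \ref{I2} act on $\C(\!(x^{-1})\!)$ as multiplication by series of degree zero. The complex $\tC(S^3)$ is trivial. Hence, if $f\colon\tC(S^3)\to\tC(Y)$ comes from a negative definite cobordism, then
\begin{equation}\label{eq:h}
f(\theta)\text{ generates }\widehat H(\tC(Y))\quad\Longrightarrow\quad h(Y)=0.
\end{equation}

\subsection{Labeling the complex}

Suppose that the perturbation is small. By compactness, each critical point $a$ lies near a unique component of the space of flat singular connections. Since $\theta$ is non-degenerate, this component is $\{\theta\}$ only if $a=\theta$. Let $\beta(a)$ be the label of the component. Given a lift of $a$, let $\cs(a)$ be the value of the unperturbed functional on the nearby lift of the component. We use the same values for $\chi a$, and we set
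\[
\ell(a)=\Big(\cs(a)-\tfrac14\gr(a),\ \beta(a)\Big)\in\Lambda.
\]
By \ref{I1}, this does not depend on the lift.

For an instanton as in \ref{I3}, put $E=\cs(a)-\cs(b)$. The next lemma is the usual energy inequality together with its equality case; compare \cite{Dae,NST,MNT}.

\begin{lem}\label{lem:energy}
Fix a cobordism $(W,S)$ of type \ref{cob-a}, \ref{cob-b} or \ref{cob-c}, and a metric on it. If the perturbations are sufficiently small, then every perturbed instanton has $E\ge0$. If $E=0$, then there is a flat singular connection on $(W,S)$ whose restrictions to the ends lie in the components associated to the limits of the instanton.
\end{lem}

\begin{proof}
Suppose that there is a sequence of counterexamples $A_i$, with perturbations tending to zero. Let $W_0$ be a fixed compact part of the manifold with cylindrical ends, outside of which the equations are the perturbed gradient flow equations.

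On $W_0$, the self-dual part of $F_{A_i}$ tends to zero uniformly. The perturbed and unperturbed functionals also differ by a quantity which tends to zero uniformly. Hence, up to an error tending to zero, $E(A_i)$ is the sum of a fixed positive multiple of $\|F_{A_i}\|^2_{L^2(W_0)}$ and the drops of the perturbed functional along the ends. All of these terms are non-negative. Since $E$ takes values in a fixed finite union of cosets of $\Z$, we conclude that $E(A_i)\ge0$ for large $i$.

We may therefore assume that $E(A_i)=0$ for all $i$, so that each of the terms above tends to zero. Then the $L^2$ norm of the curvature tends to zero on $W_0$, and uniformly on all unit length segments of the ends. We apply Uhlenbeck's compactness theorem, in the singular setting of \cite{KM}. There is no bubbling, and a subsequence converges on compact sets to a flat singular connection.

The same theorem shows that, for large $i$, all slices of the ends are uniformly close to flat connections. The slices vary continuously, and distinct components of flat connections are a positive distance apart. So all slices of a given end are near a single component. This component contains the restriction of the flat limit, and it is also the one associated to the limit of $A_i$ on that end. This is a contradiction.
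\end{proof}

\begin{prop}\label{prop:labeled}
For sufficiently small perturbations, $\tC(Y)$ is a labeled $\cS$-complex, and the maps in \ref{I2} are local.
\end{prop}

\begin{proof}
Property \ref{S1} follows from \ref{I1}. Suppose that $\langle\td a,b\rangle\ne0$. By \ref{I3} there is an instanton with
\[
\ell(a)-\ell(b)+\tfrac14=\big(E,\ \beta(a)-\beta(b)\big).
\]
If $E>0$, this is positive in $\Lambda$. Otherwise Lemma~\ref{lem:energy} shows that $E=0$ and that $a$ and $b$ are associated to the same component. Then the displayed element is zero, and neither $a$ nor $b$ is $\theta$. This proves \ref{S2}.

Similarly, if $f$ is a map in \ref{I2} and $\langle fa,b\rangle\ne0$, then $\ell(a)-\ell(b)=(E,\beta(a)-\beta(b))$ with $E\geq0$. If $E=0$, then $\beta(a)=\beta(b)$ by Lemmas~\ref{lem:energy} and~\ref{lem:label-cobordism}. In either case $\ell(a)\ge\ell(b)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:homs}}

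\begin{proof}
Fix $c\in\C$. A homology cobordism is negative definite when read in either direction. By Proposition~\ref{prop:labeled} and Lemma~\ref{lem:functor}, it gives a local equivalence between the double sequences of its ends, for all sufficiently small perturbations.

Applying this to product cobordisms shows that the class $[X_c(\tC(Y))]\in\mathfrak D$ is independent of the metric and of the sufficiently small perturbation. Applying it to arbitrary homology cobordisms shows that the class depends only on $[Y]\in\Th$. The cobordisms of type \ref{cob-c} show that it is additive under connected sum. By Proposition~\ref{prop:additive},
\[
\varphi_{c,\gamma}(Y)=\phi_\gamma\big(X_c(\tC(Y))\big)
\]
defines a homomorphism from $\Th$ to $\Z$.

The basis elements other than $\theta$ have weights in $\Omega(Y)$. Part~\eqref{homs-1} now follows from Proposition~\ref{prop:vanishing} and \eqref{eq:norm}. Part~\eqref{homs-2} follows from Proposition~\ref{prop:nonvanishing} and \eqref{eq:h}.
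\end{proof}

\section{Labels of surgeries on two-bridge knots}\label{sec:fillings}

In this section we prove Theorem~\ref{thm:fillings}. Throughout, $K$ is a hyperbolic two-bridge knot with prime determinant $p$, and $Y_n=S^3_{-1/n}(K)$.

\subsection{The Riley curve}

The knot group has a presentation $\langle a,b\mid wa=bw\rangle$, where $a$ and $b$ are meridians and $w=a^{\pm1}b^{\pm1}\cdots a^{\pm1}b^{\pm1}$ has length $p-1$. Riley \cite{Ril} showed that every irreducible representation into $\SL(\C)$ is conjugate to one of the form
\[
a\mapsto\begin{pmatrix}M&1\\0&M^{-1}\end{pmatrix},\qquad
b\mapsto\begin{pmatrix}M&0\\u&M^{-1}\end{pmatrix}.
\]
These matrices define a representation exactly when $\Phi(M,u)=0$. Here $\Phi\in\Z[M^{\pm1},u]$ has degree $(p-1)/2$ in $u$, with leading coefficient $\pm1$. The following is well known; compare \cite{Bur}.

\begin{lem}\label{lem:irreducible}
The polynomial $\Phi$ is irreducible over $\Q$.
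\end{lem}

\begin{proof}
When $M=i$, the two matrices satisfy $a^2=b^2=-1$. The relation $wa=bw$ then becomes $(ab^{-1})^p=1$. The trace of $ab^{-1}$ is $2-u$. So the roots of $\Phi(i,u)$ are the $(p-1)/2$ numbers $2-\zeta-\zeta^{-1}$, where $\zeta$ is a primitive $p$th root of unity. These are conjugate over $\Q(i)$. Hence $\Phi(i,u)$ is irreducible over $\Q(i)$. The factors of $\Phi$ have unit leading coefficients, so the claim follows.
\end{proof}

Let $\cC$ be the smooth projective model of the curve $\Phi=0$. It is irreducible over $\Q$, so its geometric components are Galois conjugate. The function $M$ is non-constant on each of them. Each point $P$ with $M(P)\ne0,\infty$ gives a representation $\rho_P$.

The longitude $\lambda$ commutes with $a$, so
\[
\rho_P(\lambda)=\begin{pmatrix}L&\tau\\0&L^{-1}\end{pmatrix},\qquad L-L^{-1}=\tau(M-M^{-1}),
\]
where $L$ and $\tau$ are rational functions on $\cC$ defined over $\Q$.

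Choose $P_0$ so that $\rho_{P_0}$ lifts the holonomy of the complete hyperbolic structure. Then $M(P_0)^2=L(P_0)^2=1$, and $\tau(P_0)\notin\R$ because the peripheral subgroup is a lattice. The displayed equation has two consequences. First, $L$ is non-constant near $P_0$, and hence on every geometric component. Second,
\begin{equation}\label{eq:cusp}
\text{if $P\ne P_0$ is close to $P_0$ and $|L(P)|=1$, then $|M(P)|\neq1$.}
\end{equation}
Indeed, otherwise $L-L^{-1}$ and $M-M^{-1}\neq 0$ would both be imaginary, and $\tau(P)$ would be real.

\subsection{The volume function}

The complement of $K$ has a geometric ideal triangulation \cite{GF}. Lift each tetrahedron to the universal cover. Its four vertices correspond to cosets $g\langle a,\lambda\rangle$ of the peripheral subgroup. The cross-ratio of the four points $\rho_P(g)\cdot\infty\in\mathbb P^1$ is a rational function $w_k$ on $\cC$, defined over $\Q$. It is not identically $0$, $1$ or $\infty$, as one sees at $P_0$. Put
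\[
V(P)=\sum_kD(w_k(P)),
\]
where $D$ is the Bloch--Wigner dilogarithm. The function $D$ is continuous on $\mathbb P^1(\C)$, so $V$ is continuous on $\cC(\C)$.

Let $\Sigma\subseteq\cC(\Qb)$ be a finite Galois-invariant set which contains the zeros and poles of $M$ and $L$, the critical points of $L$, and the points where two vertices of a tetrahedron coincide. We use the following standard properties of $V$; see \cite{NZ}, \cite[Section~4.5]{CCGLS} and \cite[Section~2]{Dun}.
\begin{enumerate}[label=($D$-\arabic*)]
\item\label{D1} $|V(P_0)|=\Vol(K)$.
\item\label{D2} On all of $\cC(\C)\setminus\Sigma$, the function $V$ is smooth, and
\[
dV=c_0\big(\log|L|\,d\arg M-\log|M|\,d\arg L\big)
\]
for a non-zero constant $c_0$ which depends only on conventions.
\item\label{D3} If $P\notin\Sigma$ and $\rho_P$ factors through $\pi_1(Y_n)$, then its volume as a representation of $\pi_1(Y_n)$ is $V(P)$.
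\end{enumerate}
For algebraic $P$ as in \ref{D3}, the label is therefore given by
\begin{equation}\label{eq:label-V}
\beta(\rho_P)(\sigma)=V(\sigma P).
\end{equation}

\subsection{Equidistribution}

Write $\hgt$ for the absolute logarithmic Weil height. The \emph{orbit measure} of an algebraic point is the uniform probability measure on its $\Gal(\Qb/\Q)$-orbit. Let $\nu_{\cC}$ be the pullback under $L$ of Haar measure on the unit circle, normalized to have mass one. It has no atoms. Its support is $\{|L|=1\}$, which contains $P_0$. We use two equidistribution theorems.
\begin{enumerate}[label=($E$-\arabic*)]
\item\label{E1} Let $P_j\in\cC(\Qb)$ be a sequence in which each point occurs only finitely often, and suppose that $\hgt(L(P_j))\to0$. Then the orbit measures converge weakly to $\nu_{\cC}$.
\item\label{E2} Let $H\subseteq\Gm^3$ be a subtorus. Let $y_j\in H(\Qb)$ be points whose coordinates have heights tending to zero, and suppose that each proper algebraic subgroup of $H$ contains only finitely many $y_j$. Then the orbit measures converge weakly to Haar measure on $H\cap(S^1)^3$.
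\end{enumerate}
Statement \ref{E2} is Bilu's theorem \cite{Bil}. Statement \ref{E1} is \cite[Theorem~3.1]{Yua}, applied to the line bundle $L^*\cO(1)$ with the pullback of the canonical metric. This bundle is ample, its metric is semipositive, and the curve has height zero. If $\cC$ is geometrically reducible, one applies that theorem to one component, at each complex embedding of its field of definition, and averages.

\begin{lem}\label{lem:equidistribute}
For each $j$, let $n_j$ be a positive multiple of $j!$, and let $P_j\in\cC(\C)$ be a point such that $\rho_{P_j}$ factors through $\pi_1(Y_{n_j})$. Then for large $j$ the point $P_j$ is algebraic and lies outside $\Sigma$. Moreover $\hgt(L(P_j))\to0$, and the orbit measures converge to $\nu_{\cC}$.
\end{lem}

\begin{proof}
The hypothesis says that $\rho_{P_j}(a)=\rho_{P_j}(\lambda)^{n_j}$. Suppose that a point $P$ occurs infinitely often. It then satisfies this relation for two different exponents, so $\rho_P(\lambda)$ has finite order. For large $j$ this order divides $n_j$, and we get $\rho_P(a)=1$, which is false. So each point occurs only finitely often. In particular $P_j\notin\Sigma$ for large $j$.

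We have $M(P_j)=L(P_j)^{n_j}$. For large $j$, the function $M-L^{n_j}$ does not vanish identically on any component, by comparing degrees. So $P_j$ is algebraic. Since $L$ is a finite map, there are constants $c_1$ and $c_2$ such that $\hgt(M(P))\le c_1\hgt(L(P))+c_2$ on $\cC(\Qb)$. Hence
\[
(n_j-c_1)\hgt(L(P_j))\le c_2.
\]
So the heights tend to zero, and \ref{E1} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fillings}}

It is enough to find an $n_0$ for each of the two parts separately. Every element of $\Omega(Y_n)$ has the form $\beta(\rho_P)$, where $\rho_P$ factors through $\pi_1(Y_n)$.

\begin{proof}[Proof of part~\eqref{fill-1} of Theorem~\ref{thm:fillings}]
Suppose that no $n_0=j!$ works. Then there are $n_j$ and $P_j$ as in Lemma~\ref{lem:equidistribute} with $\|\beta(\rho_{P_j})\|\le\Vol(K)-\delta$. By \eqref{eq:label-V}, we have $|V|\le\Vol(K)-\delta$ on the Galois orbit of $P_j$ for large $j$. Since $V$ is continuous, the same bound holds on the support of $\nu_{\cC}$. This support contains $P_0$, which contradicts \ref{D1}.
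\end{proof}

\begin{proof}[Proof of part~\eqref{fill-2} of Theorem~\ref{thm:fillings}]
Suppose that no $n_0=j!$ works. We obtain integers $n_j$ and triples $\mathbf P_j=(P^1_j,P^2_j,P^3_j)\in\cC^3$, each coordinate of which is as in Lemma~\ref{lem:equidistribute}, such that
\[
\beta(\rho_{P^1_j})=\beta(\rho_{P^2_j})+\beta(\rho_{P^3_j}).
\]
Use subscripts for the pullbacks of functions from the three factors of $\cC^3$. By \eqref{eq:label-V}, the function
\[
g=V_1-V_2-V_3
\]
vanishes on the Galois orbit of $\mathbf P_j$ for large $j$. After passing to a subsequence, the orbit measures of the $\mathbf P_j$ converge to a probability measure $\nu$ on $\cC(\C)^3$. By Lemma~\ref{lem:equidistribute}, all three marginals of $\nu$ equal $\nu_{\cC}$.

We first describe $\nu$ in the coordinates $L_i$. Consider the pairs $(H,k)$, where $H\subseteq\Gm^3$ is a subtorus and $k\ge1$, such that
\[
F=(L_1^k,L_2^k,L_3^k)
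\]
sends infinitely many $\mathbf P_j$ into $H$. Choose such a pair with $\dim H$ minimal, and pass to the corresponding subsequence. A suitable power map sends any proper algebraic subgroup of $H$ into a subtorus of smaller dimension. So such a subgroup contains only finitely many $F(\mathbf P_j)$. By \ref{E2}, the measure $F_*\nu$ is Haar measure on $H\cap(S^1)^3$.

Let $\mathcal U=(\cC(\C)\setminus\Sigma)^3$. Since $\nu_{\cC}$ has no atoms, $\nu(\mathcal U)=1$. The map $F$ is a local diffeomorphism on $\mathcal U$. So
\[
Q=\mathcal U\cap F^{-1}\big(H\cap(S^1)^3\big)
\]
is a smooth manifold with $\nu(Q)=1$. The measure $\nu$ is absolutely continuous on $Q$, because $F$ takes null sets of $Q$ to null sets of $H\cap(S^1)^3$.

Let $\fh\subseteq\R^3$ be the subspace with $H(\C)=\exp(\fh+i\fh)$. On $Q$ we have $\log|L_i|=0$. The forms $d\arg L_i$ identify each tangent space of $Q$ with $\fh$.

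Next we use the surgery equations. Put $m_i=\log|M_i|$ and $m=(m_1,m_2,m_3)$. The equations $M_i=L_i^{n_j}$ and the subtorus $H$ are defined over $\Q$. So on the Galois orbit of $\mathbf P_j$ we have
\[
m=\frac{n_j}{k}\big(\log|L_1^k|,\log|L_2^k|,\log|L_3^k|\big)\in\fh.
\]
The conditions $m\in\fh$ and $g=0$ are closed in $\mathcal U$. Hence they hold $\nu$-almost everywhere.

The points of $Q$ where $g=0$ and $d(g|_Q)\ne0$ form a hypersurface, which has measure zero. So $d(g|_Q)=0$ at $\nu$-almost every point. By \ref{D2},
\[
d(g|_Q)=-c_0\big(m_1\,d\arg L_1-m_2\,d\arg L_2-m_3\,d\arg L_3\big).
\]
Evaluating this on the tangent vector which corresponds to $m\in\fh$ gives
\begin{equation}\label{eq:pythagoras}
m_1^2=m_2^2+m_3^2\qquad\text{$\nu$-almost everywhere.}
\end{equation}

Finally, let $J=\int(\log|M|)^2\,d\nu_{\cC}$. The measure $\nu_{\cC}$ has bounded density on finitely many analytic arcs, and $\log|M|$ has only logarithmic singularities. So $J$ is finite. By \eqref{eq:cusp}, $J$ is positive. Since the three marginals of $\nu$ agree, integrating \eqref{eq:pythagoras} gives $J=2J$. This is a contradiction.
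\end{proof}

\section{An application to the homology cobordism group}\label{sec:application}

In this section we check the remaining hypotheses of Theorem~\ref{thm:homs} for our examples, and we prove Theorems~\ref{thm:summand} and~\ref{thm:main}.

\subsection{The knots $K(a_1,\dots,a_{2g})$}

\begin{lem}\label{lem:h-positive}
Let $K=K(a_1,\dots,a_{2g})$ with all $a_i\ge1$, and let $n\ge1$. Then there is a negative definite cobordism from $S^3$ to $S^3_{-1/n}(K)$, and $h(S^3_{-1/n}(K))\neq0$.
\end{lem}

\begin{proof}
Attaching a $(-1)$-framed 2-handle along a knot in a homology sphere gives a negative definite cobordism to another homology sphere. We describe a sequence of such attachments.

The knot $K(1,1,0,\dots,0)$ is the left-handed trefoil, and $-1$ surgery on it is $\Sigma(2,3,5)$. This is the first attachment. Increasing $a_i$ by one is achieved by $-1$ surgery on an unknot which encircles the $i$th band. This unknot has linking number zero with the knot, so a sequence of attachments leads from $\Sigma(2,3,5)$ to $S^3_{-1}(K)$. Finally, an attachment along a longitude of $K$ leads from $S^3_{-1/k}(K)$ to $S^3_{-1/(k+1)}(K)$.

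The manifold $\Sigma(2,3,5)$ bounds the negative definite $E_8$ plumbing. It follows that $S^3_{-1/n}(K)$ bounds a negative definite manifold whose intersection form is not diagonalizable. Fr{\o}yshov \cite{Fro} proved that $h$ is positive for every such homology sphere.
\end{proof}

\begin{lem}\label{lem:knots}
There are hyperbolic knots $K(a_1,\dots,a_{2g})$ with all $a_i\ge1$, with prime determinant, and with arbitrarily large volume.
\end{lem}

\begin{proof}
Take $K=K(2,\dots,2,a)$, with $2g$ entries and $a\ge2$. This is the two-bridge knot with fraction
\[
4-\cfrac{1}{4-\cfrac{1}{\ddots-\cfrac{1}{2a}}}=[3,1,2,1,2,\dots,2,1,2a-1],
\]
where the right side is an ordinary continued fraction with $4g-1$ entries. So $K$ is not a torus knot, and it has a reduced alternating diagram with twist number $4g-1$. It is hyperbolic by \cite{Men}. By \cite{Lac}, its volume is at least a fixed positive multiple of $4g-3$.

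The determinant of $K$ is $2ap'-p''$. Here $p'$ and $p''$ are the numerators of the fractions obtained from the left side by deleting the last entry and the last two entries, with $p''=1$ if $g=1$. They do not depend on $a$. They are coprime, and $p''$ is odd. By Dirichlet's theorem, the determinant is prime for some $a\geq2$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:summand}]
Choose positive numbers $\delta_i\to0$ with $\Vol(K)-\delta_i>2v$. By Theorem~\ref{thm:fillings}, there are integers $n_1<n_2<\cdots$ such that the manifolds $Z_i=S^3_{-1/n_i}(K)$ have the following property: the set $\Omega(Z_i)$ is sum-free, and its elements have norm greater than $\Vol(K)-\delta_i$. By Thurston's Dehn surgery theorem, we may also assume that $Z_i$ is hyperbolic. Then $\Vol(Z_i)<\Vol(K)$ by \cite[Theorem~6.5.6]{Thu}.

Lemma~\ref{lem:h-positive} and part~\eqref{homs-2} of Theorem~\ref{thm:homs} give homomorphisms $\psi_i=\varphi_{c_i,\gamma_i}$ with $\psi_i(Z_i)=1$ and $\bar\gamma_i\in\Omega(Z_i)$. Using \eqref{eq:norm}, we obtain
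\[
2v<\Vol(K)-\delta_i<\|\bar\gamma_i\|<\Vol(K).
\]
By part~\eqref{homs-1} of Theorem~\ref{thm:homs}, each $\psi_i$ vanishes on every homology sphere of volume at most $v$, and hence on $\Theta_v$.

The displayed inequalities also show that each element of $\cF$ equals $\bar\gamma_i$ for only finitely many $i$. For any homology sphere $Y$, the set $\Omega(Y)$ is finite. So part~\eqref{homs-1} of Theorem~\ref{thm:homs} implies that $\psi_i(Y)=0$ for all but finitely many $i$. In particular, after passing to a subsequence we may assume that $\psi_i(Z_j)=0$ whenever $i>j$.

We thus have a homomorphism
\[
\psi=(\psi_1,\psi_2,\dots)\colon\Th\to\bigoplus_{i\ge1}\Z
\]
which vanishes on $\Theta_v$. The matrix $(\psi_i(Z_j))$ is triangular with ones on the diagonal, so the $\psi(Z_j)$ form a basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:knots}, some knot satisfies the hypotheses of Theorem~\ref{thm:summand} for the given $v$. We obtain a surjection $\Th/\Theta_v\to\Z^\infty$. It is split by sending $\psi(Z_j)$ to $[Z_j]$, so the classes $[Z_j]$ span a $\Z^\infty$ summand.
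\end{proof}

\end{document}
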